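# Sequential Residual Balancing: The Incidental Parameter Problem with Logarithmically Many Periods

Claude

*Autonomous unpublished manuscript*

## Abstract

Nonlinear panel models with fixed effects suffer from the incidental parameter problem: with $n$ units and $T$ periods, maximum likelihood has a bias of order $1/T$ that does not average out across units. Existing general-purpose corrections restore $\sqrt{nT}$-consistent inference on common parameters when $T$ grows like a power of $n$. We show that the correct requirement is $T\gtrsim\log n$. For likelihoods that are analytic in their parameters, including dynamic probit and logit, we construct an estimator with bias $O(e^{-cT})$ and variance $O(1/(nT))$. Regressors may respond to past outcomes and to the fixed effects in an unknown, non-stationary way, subject to an overlap condition. If the average information converges and $T/\log n\to\infty$, the estimator attains the usual large-$T$ efficient variance. Conversely, for probit and logit with feedback, parameters that are $e^{-CT}$ apart can be observationally equivalent. The minimax rate in these models is therefore $(nT)^{-1/2}+e^{-\Theta(T)}$. The method adds weighted score residuals to a pilot fit, with weights chosen period by period to reduce an observable measure of imbalance.

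## 1 Introduction

Panel data let researchers control for unobserved heterogeneity by giving each unit its own parameters. In nonlinear models, the error in estimating these parameters contaminates estimates of the parameters that all units share. This is the incidental parameter problem of Neyman and Scott (1948); see Lancaster (2000) and Arellano and Honoré (2001) for surveys.

The problem is hardest when regressors respond to past outcomes. For example, a physician may adjust a treatment in light of a patient's earlier symptoms and of traits that the analyst does not see. With such *feedback*, even the logit coefficient is not point identified for any fixed number of periods (Bonhomme, Dano and Graham, 2023).

The standard response is to let the number of periods $T$ grow with the number of units $n$, and to remove the leading terms of the bias. First-order corrections allow $T\gg n^{1/3}$ (Li, Lindsay and Waterman, 2003; Hahn and Newey, 2004). Corrections of higher fixed order allow smaller powers of $n$ (Dhaene and Jochmans, 2015; Bonhomme, Jochmans and Weidner, 2024). Numerical work suggests that much shorter panels may be informative (Honoré and Tamer, 2006; Dhaene and Weidner, 2023). To our knowledge, the gap between these two literatures has remained open: how fast must $T$ grow for the incidental parameter problem to disappear?

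We show that the answer is $T\asymp\log n$. For analytic likelihoods, $T\ge C\log n$ suffices for $\sqrt{nT}$-consistent estimation, with no model for the feedback and no stationarity or mixing assumption. For probit and logit with feedback, if $T\le c\log n$, then no estimator converges faster than $n^{-1/4}$.

Our starting point is approximate residual balancing, which Athey, Imbens and Wager (2018) developed for high-dimensional linear models with cross-sectional data. They correct a pilot fit by a weighted sum of residuals, and observe that the remaining bias is at most the pilot's error times an observable imbalance. The weights can thus be chosen to reduce that imbalance directly. Overlap ensures that this is possible, and the assignment mechanism is never estimated.

Two obstacles arise in panels. Nonlinearity means that every power of the pilot's error must be balanced, and feedback means that each weight must be fixed before its residual is seen. We therefore let the weights be analytic *functions* of the parameter and choose them one period at a time. In a suitable Hilbert norm, a single period removes a constant fraction of the imbalance at all orders at once.

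Section 2 motivates the procedure through an error decomposition. Section 3 gives its risk, its limiting distribution and the lower bounds. Proofs are collected in the appendix.

## 2 Estimating Common Parameters and Average Effects in Short Panels

### 2.1 Setting and Notation

We observe $n$ independent units, and omit the unit index $i$ when discussing one of them. A unit has observations $Z_1,\dots,Z_T$ adapted to a filtration $(\mathcal F_t)$. It also has an unobserved $\mathcal F_0$-measurable parameter $\beta$ in the interior of a compact convex set $K\subset\mathbb R^k$.

Typically $\beta_i=(\theta,\alpha_i)$, where $\theta\in\mathbb R^p$ is common and $\alpha_i$ is a vector of fixed effects. Our target is $n^{-1}\sum_i f(\beta_i)$ for a known function $f$. This covers both the coordinates of $\theta$ and average effects.

Let $\ell_t(z)=\ell(Z_t;z)$ be a known criterion, usually the log-likelihood of the period-$t$ outcome given the regressors. Its gradient $s_t=\nabla\ell_t$ serves as a generalized residual. We write $|\cdot|$ for the Euclidean norm of a vector or the Frobenius norm of a matrix. For a fixed $R>0$, let
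$$\mathcal U=\{z\in\mathbb C^k:\ \max_j|z_j-y_j|<2R\text{ for some }y\in K\}.$$

**Assumption 1 (Analyticity).** The functions $f$ and $\ell_t$ are holomorphic on $\mathcal U$ and real at real points. For a constant $M$, we have $\sup_{\mathcal U}|f|\le M$, and $M_t=\sup_{\mathcal U}|\ell_t|$ satisfies $\mathbb E[e^{M_t/M}\mid\mathcal F_{t-1}]\le2$.

**Assumption 2 (Sequential Overlap).** For a constant $\lambda>0$, all $t$ and all $z\in K$,
$$\mathbb E[\ell_t(\beta)-\ell_t(z)\mid\mathcal F_{t-1}]\ge\tfrac\lambda2|z-\beta|^2 .$$

Differentiating at $z=\beta$ and using Cauchy's estimates gives
$$\mathbb E[s_t(\beta)\mid\mathcal F_{t-1}]=0,\qquad \lambda I\preceq J_t:=-\mathbb E[\nabla^2\ell_t(\beta)\mid\mathcal F_{t-1}]\preceq\bar\lambda I,\tag{1}$$
where $\bar\lambda=kM/R^2$. Throughout, $c$ and $C$ denote positive constants that depend only on $k,K,R,M,\lambda$ and the tuning constant $\bar\eta$ introduced below.

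Our leading example is binary choice with bounded regressors:
$$\mathbb P(Y_t=1\mid\mathcal F_{t-1},X_t)=\Psi(X_t\cdot\beta).\tag{2}$$
Here $\Psi$ is a real analytic distribution function on $\mathbb R$ with $\Psi'>0$, such as the normal or the logistic. Assumption 1 holds for the log-likelihood when $R$ is small, because $\log\Psi$ and $\log(1-\Psi)$ are analytic. By Pinsker's inequality, Assumption 2 holds whenever $\mathbb E[X_tX_t^\top\mid\mathcal F_{t-1}]\succeq cI$.

For a binary treatment $W_t$ and $X_t=(W_t,1)$, this is ordinary overlap: the propensity $\mathbb P(W_t=1\mid\mathcal F_{t-1})$ stays away from 0 and 1. It may otherwise depend arbitrarily on time, the history and $\alpha$. The dynamic model $X_t=(W_t,Y_{t-1},1)$ is covered by treating each pair of consecutive periods as one period. Indeed, given the history before the pair, the second period's $(W_t,Y_{t-1})$ takes each of its four values with probability bounded below. The assumptions also allow unbounded outcomes, as in Poisson regression with bounded regressors.

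### 2.2 Baselines and Background

#### 2.2.1 Exact Differencing

One approach seeks a moment condition that holds for every value of the fixed effect (Bonhomme, 2012). When such conditions identify $\theta$, a fixed $T$ is enough. They exist only in special models, however. For two-period binary choice, Chamberlain (2010) shows that positive information requires the logistic link. Feedback restricts the possibilities further (Chamberlain, 2022; Bonhomme, Dano and Graham, 2023).

#### 2.2.2 Large-$T$ Corrections

A second approach expands the bias in powers of $1/T$ and removes the first $q$ terms. The remainder, of order $T^{-q-1}$, is negligible relative to $(nT)^{-1/2}$ when $n\ll T^{2q+1}$. For predetermined regressors, these expansions rely on stationarity and mixing (Fernández-Val, 2009; Hahn and Kuersteiner, 2011; Dhaene and Jochmans, 2015). No fixed $q$ reaches logarithmic $T$.

### 2.3 Sequential Residual Balancing

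Let $\hat\beta$ be a pilot estimate computed from a unit's first $m$ periods. For $t>m$, let $\gamma_t(\cdot)$ be a vector of $k$ analytic functions determined by the data before period $t$. Define
$$G_t(z)=f(z)+\sum_{r=m+1}^t\gamma_r(z)\cdot s_r(z),\qquad \hat f=G_T(\hat\beta).\tag{3}$$
Thus $\hat f$ is a plug-in estimate plus weighted residuals. By (1), the increments of $G_t(\beta)$ have conditional mean zero. We cannot evaluate $G_T$ at $\beta$, but this matters little if $G_T$ is nearly constant.

To measure non-constancy, fix $\rho>0$, put $u=(z-\hat\beta)/\rho$, and expand $G(z)=\sum_\nu G_\nu u^\nu$ in multi-index notation. Set
$$\|G\|^2=\sum_\nu\frac{\nu!}{|\nu|!}G_\nu^2,\qquad [G]=\|G-G(\hat\beta)\|,$$
where $|\nu|=\sum_j\nu_j$. This is the norm of Drury (1978) and Arveson (1998). We call $[G]$ the *imbalance*. The following is the analogue of Proposition 1 of Athey, Imbens and Wager (2018).

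**Proposition 1.** *If $|\hat\beta-\beta|\le\rho/2$, then*
$$\Big|\hat f-f(\beta)-\sum_{t=m+1}^T\gamma_t(\beta)\cdot s_t(\beta)\Big|\le\frac2\rho\,[G_T]\,|\hat\beta-\beta|.$$

It remains to choose the weights. Near $\hat\beta$, a residual behaves on average like $-J_t(z-\hat\beta)$. Pretending that $J_t=I$, we trade off the size of the weights against the imbalance they leave:
$$\gamma_t=\operatorname*{argmin}_\gamma\Big\{(1-\eta_t)\rho^2\sum_j\|\gamma_j\|^2+\eta_t\big[G_{t-1}-(z-\hat\beta)\cdot\gamma\big]^2\Big\}.\tag{4}$$
For $0<\eta_t<1$, the solution does not depend on $\rho$ and is given by
$$\gamma_t=\eta_t\,DG_{t-1},\qquad (DG)(z)=\int_0^1\nabla G\big(\hat\beta+x(z-\hat\beta)\big)\,dx.\tag{5}$$
The analysis will only need $J_t\succeq\lambda I$. Small steps $\eta_t$ keep the variance low, while steps of constant size remove imbalance geometrically. We therefore increase the steps as the imbalance falls.

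> **Procedure 1. Sequential Residual Balancing.**
> Fix an integer $1\le m\le T/4$ and a small constant $\bar\eta>0$. Put $N=T-3m$ and $\kappa=8/\lambda$. For each unit:
>
> 1. Let $\hat\beta$ maximize $\sum_{t\le m}\ell_t$ over $K$. Let $\hat J$ be $-m^{-1}\sum_{t\le m}\nabla^2\ell_t(\hat\beta)$, with its eigenvalues clipped to $[\lambda,\bar\lambda]$.
> 2. For $m<t\le T-2m$, use the constant weights $\gamma_t=N^{-1}\hat J^{-1}\nabla f(\hat\beta)$.
> 3. For $T-2m<t\le T$, use the weights (5) with
> $$\eta_t=\frac{\kappa}{\kappa/\bar\eta+(T-m-t)_+}.$$
> 4. Report $\hat f=G_T(\hat\beta)$.

The Taylor coefficients of $G_t$ up to degree $d$ depend only on those of $G_{t-1}$ up to degree $d+1$. Truncating all series at degree $2m$ therefore computes $\hat f$ exactly. For fixed $k$, given the pilot and the Taylor coefficients, this takes a number of arithmetic operations polynomial in $T$.

### 2.4 Connection to Higher-Order Orthogonality

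Projected scores (Waterman and Lindsay, 1996) and their extension by Bonhomme, Jochmans and Weidner (2024) cancel the first $q$ derivatives of an *expected* estimating equation in the fixed effect. The projections involve expectations over a unit's trajectory, which under feedback depend on the unknown law of the regressors.

Procedure 1 instead flattens the *realized* function $G_t$. That function is observed, so any imbalance left by one period can be corrected in the next. This is why the feedback mechanism need not be estimable.

### 2.5 Related Work

The closest methodological precursor, besides Athey, Imbens and Wager (2018), is the $W$-decorrelation of Deshpande, Mackey, Syrgkanis and Taddy (2018). They de-bias least squares on adaptively collected data by recursively shrinking a matrix of imbalances. Our recursion can be viewed as a nonlinear, infinite-order version of theirs. Viviano and Bradic (2021) develop balancing for dynamic treatments under linear models without fixed effects.

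The operator $D$ is the classical Leibenson solution of Gleason's problem (Rudin, 1980, §6.6). With i.i.d. coin tosses, a link between analyticity and exponentially accurate unbiased estimation appears in Nacu and Peres (2005).

Exponential rates have appeared in panels for *average effects*. Chernozhukov, Fernández-Val, Hahn and Newey (2013) obtain exponentially shrinking bounds for discrete regressors. Beyhum, Dhaene, Pakel and Weidner (2026) obtain exponentially small bias by approximately inverting the likelihood of the whole trajectory. For common parameters, Dhaene and Weidner (2023) construct approximate moment conditions from that likelihood and document their accuracy numerically. We are not aware of an earlier general $\sqrt{nT}$ guarantee for common parameters with logarithmic $T$, even under strict exogeneity. Our main lower bound is a quantitative version of the non-identification theorem of Bonhomme, Dano and Graham (2023).

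## 3 Asymptotics of Sequential Residual Balancing

### 3.1 Exponentially Small Bias under Overlap

The main step is that the imbalance contracts, whatever the feedback mechanism does.

**Lemma 2.** *Under Assumptions 1 and 2, there are $\rho\in(0,1/2]$ and $\eta^*>0$, depending only on $k,R,M,\lambda$, with the following property. If $\bar\eta\le\eta^*$, then on the event $\mathcal E=\{|\hat\beta-\beta|\le\rho^2\}$, for every $t>T-2m$,*
$$\mathbb E\big([G_t]^2\mid\mathcal F_{t-1}\big)\le(1-\lambda\eta_t)[G_{t-1}]^2 .$$

The pilot only needs constant accuracy, which it has with exponentially high probability. Combining the lemma with Proposition 1 gives our main guarantee.

**Theorem 3.** *Suppose that Assumptions 1 and 2 hold, and that $\bar\eta$ is sufficiently small in terms of $k,K,R,M,\lambda$. Then*
$$\mathbb E\big|\mathbb E[\hat f-f(\beta)\mid\mathcal F_m]\big|\le Ce^{-cm},\qquad \mathbb E\big(\hat f-f(\beta)\big)^2\le C/m .$$

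**Corollary 4.** *Under the conditions of Theorem 3, with $T\ge4$ and $m=\lfloor T/4\rfloor$,*
$$\mathbb E\Big(\frac1n\sum_{i=1}^n\big(\hat f_i-f(\beta_i)\big)\Big)^2\le C\Big(\frac1{nT}+e^{-cT}\Big).$$

For $T\ge C\log n$, the average of the $\hat f_i$ is thus $\sqrt{nT}$-consistent. The units need not be identically distributed, and every coordinate of $\beta_i$ may vary across them.

### 3.2 Efficient Inference

For a limiting distribution, we need the information to stabilize.

**Assumption 3 (Stable Likelihood).** The units are i.i.d. copies of one infinite process, with $\beta_i=(\theta,\alpha_i)$ for a fixed $\theta$. The information identity $\mathbb E[s_t(\beta)s_t(\beta)^\top\mid\mathcal F_{t-1}]=J_t$ holds. For some $\mathcal F_0$-measurable matrix $\bar J$,
$$\omega(m):=\sup_{t\ge m}\mathbb E\Big|\frac1t\sum_{r\le t}J_r-\bar J\Big|^2\to0 .$$

Let $P=(I_p\ \ 0)$, and define $\mathcal I=\mathbb E[(P\bar J^{-1}P^\top)^{-1}]$. This is the information for $\theta$ after projecting out the fixed effects. Its inverse is the limiting variance of bias-corrected maximum likelihood in long panels.

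Apply Procedure 1 to each coordinate of $\theta$ to obtain $\hat\theta_i$, and pool the results:
$$\hat\theta=\Big(\sum_i\Omega_i\Big)^{-1}\sum_i\Omega_i\hat\theta_i,\qquad \Omega_i=(P\hat J_i^{-1}P^\top)^{-1}.$$

**Theorem 5.** *Suppose that Assumption 3 and the conditions of Theorem 3 hold. There is a constant $C_0$ such that, if $n\to\infty$, $C_0\log n\le m\le T/4$ and $T(\omega(m)+1/m)/m\to0$, then*
$$\sqrt{n(T-3m)}\,(\hat\theta-\theta)\Rightarrow\mathcal N(0,\mathcal I^{-1}),\qquad \frac1n\sum_i\Omega_i\to_p\mathcal I .$$

The choice $m=\lfloor T/4\rfloor$ gives valid confidence intervals as soon as $T\ge C\log n$. If $T/\log n\to\infty$, we may let $m/T$ tend to zero slowly, and then
$$\sqrt{nT}\,(\hat\theta-\theta)\Rightarrow\mathcal N(0,\mathcal I^{-1}).$$
When $\omega(m)=O(1/m)$, any $m$ with $\max\{\sqrt T,\log n\}\ll m\ll T$ will do.

### 3.3 Logarithmically Many Periods Are Necessary

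Fix a link $\Psi$ as in (2). Let $\mathcal P_T$ be the set of laws for one unit under which
$$\mathbb P(Y_t=1\mid\mathcal F_{t-1},W_t)=\Psi(\alpha+\theta W_t),\qquad \tfrac14\le\mathbb P(W_t=1\mid\mathcal F_{t-1})\le\tfrac34 .$$
Here $\theta\in(-2,2)$ is fixed, $\alpha\in(-2,2)$ is random, and $\mathcal F_t$ is generated by $\alpha$ and the first $t$ pairs $(W,Y)$.

Let $\mathcal R(n,T)$ be the minimax root-mean-squared error for $\theta$ from $n$ i.i.d. units. Let $\mathcal D(T)$ be the supremum of $|\theta-\theta'|$ over pairs of laws in $\mathcal P_T$ with the same distribution of observables.

**Theorem 6.** *There are constants depending only on $\Psi$ such that, for all $n\ge1$ and $T\ge4$,*
$$ce^{-CT}\le\mathcal D(T)\le Ce^{-cT},$$
$$c\Big(\frac1{\sqrt{nT}}+e^{-CT}\Big)\le\mathcal R(n,T)\le C\Big(\frac1{\sqrt{nT}}+e^{-cT}\Big).$$

In particular, $\mathcal R(n,T)\asymp(nT)^{-1/2}$ when $T\ge C\log n$, whereas $\mathcal R(n,T)\ge cn^{-1/4}$ when $T\le c\log n$.

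Without feedback, particular models such as the logit need fewer periods. Even so, the exponential order in Theorem 3 cannot be improved uniformly under our assumptions.

**Proposition 7.** *There are fixed $K,R,M,\lambda$ such that, for each $T$, some likelihood satisfies Assumptions 1 and 2, has observations that are i.i.d. given $\beta$, and admits two observationally equivalent values of $\theta$ at distance $5^{-T-1}/2$.*

## 4 Discussion

Residual balancing reduces the number of periods needed in analytic panel models from a power of $n$ to a multiple of $\log n$. This order is optimal for the class, and for probit and logit individually when feedback is unrestricted.

Several questions remain. The constants in the two exponents of Theorem 6 do not match, and we have not determined the threshold for probit under strict exogeneity. Assumption 2 asks each unit to be informative about all of $\beta_i$, which excludes unrestricted time effects. Finally, the procedure uses known bounds on the model constants, and the step cap $\bar\eta$ from our proof is conservative. We have not studied data-driven tuning or finite-sample performance.

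## Appendix A. Proofs

Write $\Delta=|\hat\beta-\beta|$ and $T_0=T-2m$. By Cauchy's estimates, all derivatives of $\ell_t$ of order at most three are bounded on $K$ by $CM_t$. Assumption 1 gives $\mathbb E[M_t\mid\mathcal F_{t-1}]\le M$ and $\mathbb E[M_t^4\mid\mathcal F_{t-1}]\le C$.

If $\xi_t$ are martingale differences with $|\xi_t|\le C(1+M_t)$, then $\mathbb E[e^{x\xi_t}\mid\mathcal F_{t-1}]\le e^{Cx^2}$ for $|x|\le c$. Chernoff's bound therefore gives, for each $\epsilon>0$,
$$\mathbb P\Big(\Big|\frac1m\sum_{t\le m}\xi_t\Big|>\epsilon\Big)\le2e^{-c_\epsilon m}.\tag{6}$$

We first record some standard properties of the norm. Let $\langle\cdot,\cdot\rangle$ be its inner product, and put $\|H\|_1=\sum_\nu|H_\nu|$.

**Lemma 8.** *For $G$ and $H$ of finite norm:*

*(a) $\langle G,(z-\hat\beta)_jH\rangle=\rho^2\langle D_jG,H\rangle$ and $\sum_j\|D_jG\|^2=\rho^{-2}[G]^2$.*

*(b) $\|HG\|\le\|H\|_1\|G\|$.*

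*(c) $|\nabla G(\hat\beta)|\le[G]/\rho$. If $|z-\hat\beta|\le\rho/2$, then $|G(z)-G(\hat\beta)|\le2[G]\,|z-\hat\beta|/\rho$.*

*(d) Suppose $\rho\le R/(2k)$, and that $H$ is holomorphic and bounded by $B$ on the polydisc of radius $R$ about $\hat\beta$. Then $\sum_{|\nu|\ge d}|H_\nu|\le2B(k\rho/R)^d$.*

*Proof.* Let $U_j$ denote multiplication by $u_j$. It maps distinct monomials to distinct monomials, and multiplies the squared norm of $u^\nu$ by $(\nu_j+1)/(|\nu|+1)\le1$. So $U_j$ is a contraction, which gives (b).

Its adjoint satisfies $U_j^*1=0$ and $U_j^*u^\nu=(\nu_j/|\nu|)u^{\nu-e_j}$. Hence
$$U_j^*=\rho D_j,\qquad \sum_jU_jU_j^*G=G-G(\hat\beta),\tag{7}$$
which gives (a).

The first claim in (c) follows by keeping only the linear terms of $G$. The second follows from Cauchy–Schwarz and the identity $\sum_{|\nu|=d}(d!/\nu!)|u^\nu|^2=|u|^{2d}$.

For (d), Cauchy's estimates give $|H_\nu|\le B(\rho/R)^{|\nu|}$, and there are at most $k^j$ multi-indices of degree $j$. ∎

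To verify (5), put $g=\rho\gamma$ and $Ug=\sum_jU_jg_j$. The first-order condition for the strictly convex problem (4) is $((1-\eta_t)I+\eta_tU^*U)g=\eta_tU^*G_{t-1}$. By (7), it is solved by $g=\eta_tU^*G_{t-1}$.

### Proof of Proposition 1

The expression inside the absolute value equals $G_T(\hat\beta)-G_T(\beta)$. Apply Lemma 8(c). ∎

### Proof of Lemma 2

Take $\rho\le\min\{1/2,R/(2k)\}$. Constants in this proof do not depend on $\rho$ or $\bar\eta$. Write $G=G_{t-1}$, $G^\circ=G-G(\hat\beta)$, $Q=DG$ and $\eta=\eta_t$. Since $G^\circ$ is orthogonal to constants,
$$[G_t]^2=[G]^2+2\eta\langle G^\circ,Q\cdot s_t\rangle+\eta^2[Q\cdot s_t]^2.\tag{8}$$

Each coordinate of $s_t$ is bounded by $M_t/R$ on the polydisc of radius $R$ about $\hat\beta$. Lemma 8(a), (b) and (d) therefore give
$$\|Q\cdot s_t\|\le CM_t[G]/\rho.\tag{9}$$
By induction, every $G_t$ has finite norm.

For the cross term, decompose
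$$s_t(z)=s_t(\beta)+\nabla^2\ell_t(\beta)(z-\hat\beta)+h_t(z).$$
In the variable $u$, the constant coefficient of $h_t$ is at most $CM_t\Delta$, and its linear coefficients are at most $CM_t\rho\Delta$. By Lemma 8(d), the absolute values of its remaining coefficients sum to at most $CM_t\rho^2$. On $\mathcal E$ we thus have $\|h_{tj}\|_1\le CM_t\rho^2$ for each $j$, and so
$$|\langle G^\circ,Q\cdot h_t\rangle|\le CM_t\rho[G]^2 .$$

The quantities $G$, $\hat\beta$ and $\beta$ are $\mathcal F_{t-1}$-measurable. By (1), the term containing $s_t(\beta)$ has conditional mean zero. By Lemma 8(a), the Hessian term has conditional mean
$$-\sum_{j,l}(J_t)_{jl}\langle G^\circ,(z-\hat\beta)_lQ_j\rangle=-\rho^2\sum_{j,l}(J_t)_{jl}\langle Q_l,Q_j\rangle\le-\lambda\rho^2\sum_j\|Q_j\|^2=-\lambda[G]^2 .$$
The inequality holds because $J_t\succeq\lambda I$ and the Gram matrix of the $Q_j$ is positive semidefinite.

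Substituting into (8), we obtain
$$\mathbb E([G_t]^2\mid\mathcal F_{t-1})\le\big(1-2\lambda\eta+C\rho\eta+C\eta^2/\rho^2\big)[G]^2 .$$
Choose $\rho$ so that $C\rho\le\lambda/2$. Then choose $\eta^*\le\min\{1/2,1/\lambda\}$ so that $C\eta^*/\rho^2\le\lambda/2$. ∎

From now on, $\rho$ is fixed and absorbed into the constants.

### Proof of Theorem 3

We need a bound for the pilot and a bound on the noise added by balancing.

**Lemma 9.** *We have $\mathbb E\Delta^2\le C/m$ and $\mathbb P(\mathcal E^c)\le Ce^{-c_1m}$, where $c_1>0$ does not depend on $\bar\eta$.*

*Proof.* Let $\bar\ell=m^{-1}\sum_{t\le m}\ell_t$. By (6), $m^{-1}\sum_{t\le m}M_t\le M+1$ except with exponentially small probability. On that event, the first three derivatives of $\bar\ell$ are bounded on $K$ by a constant $C_1$.

Fix $\epsilon>0$, and take a finite net of $K$ with mesh $\min\{\epsilon/2,\lambda\epsilon^2/(32C_1)\}$. By (6) and Assumption 2, except with probability $C_\epsilon e^{-c_\epsilon m}$, every net point $y$ satisfies
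$$\bar\ell(y)-\bar\ell(\beta)\le-\tfrac\lambda2|y-\beta|^2+\lambda\epsilon^2/32 .$$
If $|z-\beta|\ge\epsilon$, passing to the nearest net point gives $\bar\ell(z)-\bar\ell(\beta)\le-\lambda\epsilon^2/16<0$. Thus $\mathbb P(\Delta\ge\epsilon)\le C_\epsilon e^{-c_\epsilon m}$. Taking $\epsilon=\rho^2$ proves the second claim.

Next, (6) gives $\nabla^2\bar\ell(\beta)\preceq-(3\lambda/4)I$ except with exponentially small probability. For a small constant $\epsilon$, these events together imply $\nabla^2\bar\ell\preceq-(\lambda/2)I$ on the segment from $\beta$ to $\hat\beta$. Hence
$$0\le\bar\ell(\hat\beta)-\bar\ell(\beta)\le|\nabla\bar\ell(\beta)|\Delta-\lambda\Delta^2/4 .$$
The first claim follows because $\mathbb E|\nabla\bar\ell(\beta)|^2\le C/m$ and $K$ is bounded. ∎

**Lemma 10.** *Suppose $\bar\eta\le\eta^*$, and let $v_0=\nabla G_{T_0}(\hat\beta)$. On $\mathcal E$,*
$$\mathbb E([G_T]^2\mid\mathcal F_{T_0})\le e^{-\lambda\bar\eta m}[G_{T_0}]^2,$$
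$$\mathbb E\big((G_T(\beta)-G_{T_0}(\beta))^2\mid\mathcal F_{T_0}\big)\le\frac Cm\Big(|v_0|^2+[G_{T_0}]^2\Big(\Delta^2+\frac1m\Big)\Big).$$

*Proof.* Relabel period $T_0+j$ as $j$, for $0\le j\le2m$, and condition throughout on the data and latent variables up to period $T_0$. Put $S_j=\sum_{l=1}^j\eta_l$. Lemma 2 gives
$$\mathbb E[G_j]^2\le e^{-\lambda S_j}[G_0]^2.\tag{10}$$
The first claim follows since $S_{2m}\ge\bar\eta m$.

*The gradient.* Let $v_j=\nabla G_j(\hat\beta)$ and $Q=DG_{j-1}$, so that $Q(\hat\beta)=v_{j-1}$. Differentiating the update gives $v_j=v_{j-1}+\eta_j\xi_j$, where
$$\xi_j=\nabla^2\ell_j(\hat\beta)v_{j-1}+\sum_l s_{jl}(\hat\beta)\nabla Q_l(\hat\beta).$$
Lemma 8 bounds $|v_{j-1}|$ and each $|\nabla Q_l(\hat\beta)|$ by $C[G_{j-1}]$. Thus $|\xi_j|\le CM_j[G_{j-1}]$. Replacing $\hat\beta$ by $\beta$ in the derivatives of $\ell_j$ and using (1), we get
$$\big|\mathbb E[\xi_j\mid\mathcal F_{j-1}]+J_jv_{j-1}\big|\le C\Delta[G_{j-1}].$$
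Expanding the square and applying Young's inequality gives
$$\mathbb E(|v_j|^2\mid\mathcal F_{j-1})\le(1-\lambda\eta_j)|v_{j-1}|^2+C(\eta_j\Delta^2+\eta_j^2)[G_{j-1}]^2 .$$
The steps are nondecreasing and satisfy $\lambda\eta_j\le1$. Iterating with (10) therefore yields
$$\mathbb E|v_j|^2\le e^{-\lambda S_j}\big(|v_0|^2+C[G_0]^2S_j(\Delta^2+\eta_j)\big).\tag{11}$$

*The martingale.* The $j$th increment of $G_j(\beta)$ is $\eta_jQ(\beta)\cdot s_j(\beta)$. By Lemma 8(a) and (c), $|Q(\beta)|\le|v_{j-1}|+C\Delta[G_{j-1}]$. Orthogonality of the increments, (10) and (11) give
$$\mathbb E(G_{2m}(\beta)-G_0(\beta))^2\le C\sum_j\eta_j^2e^{-\lambda S_j}\Big(|v_0|^2+[G_0]^2(1+S_j)(\Delta^2+\eta_j)\Big).\tag{12}$$

*The step sizes.* Write $\eta_j=\kappa/d_j$ with $d_j=\kappa/\bar\eta+(m-j)_+$. Comparison with an integral gives $S_j\ge\kappa\log(d_0/d_j)$. Since $d_0\ge m$ and $\kappa=8/\lambda$, it follows that $\eta_j\le(\kappa/m)e^{\lambda S_j/8}$. For $q\in\{1,2\}$, then,
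$$\sum_j\eta_j^{1+q}(1+S_j)e^{-\lambda S_j}\le\frac C{m^q}\sum_j\eta_je^{-\lambda S_j/2}\le\frac C{m^q}\int_0^\infty e^{-\lambda x/2}\,dx .$$
Inserting this in (12) proves the second claim. ∎

We now prove the theorem. Put $w=\hat J^{-1}\nabla f(\hat\beta)$ and $\bar s=N^{-1}\sum_{t=m+1}^{T_0}s_t(\beta)$. The vector $w$ is bounded and $\mathcal F_m$-measurable. Lemma 8(d) and (1) give
$$\mathbb E(\|G_{T_0}\|^2\mid\mathcal F_m)\le C,\qquad \mathbb E(|\bar s|^2\mid\mathcal F_m)\le C/N.\tag{13}$$

First consider $\mathcal E^c\in\mathcal F_m$. The bound (9) holds there too, so $\|G_t\|\le(1+C\eta_tM_t)\|G_{t-1}\|$ for $t>T_0$. Consequently
$$\mathbb E(\|G_T\|^2\mid\mathcal F_m)\le Ce^{C_2\bar\eta m},$$
where $C_2$ does not depend on $\bar\eta$. We require $\bar\eta\le\min\{\eta^*,c_1/(2C_2)\}$. Since $|\hat f|\le\|G_T\|$, Lemma 9 gives
$$\mathbb E\big[(\hat f-f(\beta))^2\mathbf 1_{\mathcal E^c}\big]\le Ce^{-c_1m/2}.\tag{14}$$

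On $\mathcal E$, write
$$\hat f-f(\beta)=w\cdot\bar s+\big(G_T(\beta)-G_{T_0}(\beta)\big)+\big(G_T(\hat\beta)-G_T(\beta)\big).$$
The first two terms have mean zero given $\mathcal F_m$. By Proposition 1, Lemma 10 and (13), the third has conditional second moment at most $Ce^{-\lambda\bar\eta m}$. Together with (14), this proves the bias bound.

Because $\Delta$ is $\mathcal F_m$-measurable, Lemma 9 and (13) give $\mathbb E([G_{T_0}]^2\Delta^2)\le C/m$. Lemma 10 and (14) then imply
$$\mathbb E\big(\hat f-f(\beta)-w\cdot\bar s\big)^2\le\frac Cm\Big(\mathbb E|v_0|^2+\frac1m\Big).\tag{15}$$
Finally, $\mathbb E|v_0|^2\le C$ by Lemma 8(c) and (13), and $N\ge m$. This proves the second-moment bound. ∎

### Proof of Corollary 4

The errors $\hat f_i-f(\beta_i)$ are independent. By Theorem 3, their means are $O(e^{-cT})$ and their variances are $O(1/T)$. ∎

### Proof of Theorem 5

Put $\epsilon_m=\omega(m)+1/m$. We first claim that, for both $A=\{1,\dots,m\}$ and $A=\{m+1,\dots,T_0\}$,
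$$\mathbb E\Big|\frac1{|A|}\sum_{t\in A}\nabla^2\ell_t(\hat\beta)+\bar J\Big|^2\le C\epsilon_m.\tag{16}$$
There are three contributions.

- Replacing $\hat\beta$ by $\beta$ costs at most $C\Delta\bar M_A$, where $\bar M_A$ is the average of $M_t$ over $A$. Its second moment is $O(1/m)$. For the second window, condition on $\mathcal F_m$ and use Lemma 9. For the first, split on $\{\bar M_A\le M+1\}$ and use Cauchy–Schwarz and (6) on the complement.
- The martingale differences $\nabla^2\ell_t(\beta)+J_t$ contribute $O(1/m)$.
- The average of $J_t-\bar J$ contributes $O(\omega(m))$. For the second window, write it as a difference of two initial sums and use $N\ge T/4$.

This proves (16). Clipping eigenvalues is the Frobenius projection onto the convex set $\{J:\lambda I\preceq J\preceq\bar\lambda I\}$, which contains $\bar J$. Hence $\mathbb E|\hat J-\bar J|^2\le C\epsilon_m$. Moreover,
$$v_0=\Big(\hat J+\frac1N\sum_{t=m+1}^{T_0}\nabla^2\ell_t(\hat\beta)\Big)w,$$
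so $\mathbb E|v_0|^2\le C\epsilon_m$.

Let $L(J)=(PJ^{-1}P^\top)^{-1}PJ^{-1}$, which is Lipschitz on that convex set. Define $r_i$ by
$$\Omega_i(\hat\theta_i-\theta)=L(\bar J_i)\bar s_i+r_i .$$
By (13) and (15), $\mathbb E|r_i|^2\le C\epsilon_m/m$. The first term on the right has mean zero, and $\Omega_i$ is bounded and $\mathcal F_m$-measurable. Theorem 3 thus gives $|\mathbb Er_i|\le Ce^{-cm}$. It follows that
$$nN\,\mathbb E\Big|\frac1n\sum_ir_i\Big|^2\le C\frac{T\epsilon_m}m+CnTe^{-2cm}.$$
The first term vanishes by assumption. That assumption also forces $T\le m^2$ eventually, so the second term vanishes when $C_0\ge1/c$.

The vectors $\sqrt N L(\bar J_i)\bar s_i$ are i.i.d. and centered. They have bounded fourth moments by Burkholder's inequality. By the information identity, their covariance is
$$\mathbb E\Big[L(\bar J)\Big(\frac1N\sum_{t=m+1}^{T_0}J_t\Big)L(\bar J)^\top\Big]\to\mathbb E\big[L(\bar J)\bar JL(\bar J)^\top\big]=\mathcal I .$$
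Finally, $n^{-1}\sum_i\Omega_i\to_p\mathcal I$, since the $\Omega_i$ are bounded and independent and $\mathbb E|\hat J-\bar J|^2\to0$. Lyapunov's theorem and Slutsky's lemma complete the proof. ∎

### Proof of Theorem 6

*Upper bounds.* The class satisfies Assumptions 1 and 2 with $K=[-2,2]^2$, so Corollary 4 bounds $\mathcal R(n,T)$. Two observationally equivalent laws give the same expectation to the single-unit estimator of $\theta$. Theorem 3 therefore bounds $\mathcal D(T)$.

*The parametric term.* Set $\alpha=0$ and assign treatments by fair coin flips. The Kullback–Leibler divergence between the samples under $\theta=0$ and $\theta=c/\sqrt{nT}$ is $O(c^2)$. Le Cam's two-point bound gives $\mathcal R(n,T)\ge c'/\sqrt{nT}$.

*The exponential term.* Since $\mathcal R(n,T)\ge\mathcal D(T)/2$, it suffices to construct two observationally equivalent laws.

The functions $1$, $\Psi(\alpha)$ and $\Psi(\alpha+1)$ are linearly independent on $(-2,2)$. Indeed, any linear relation extends to $\mathbb R$ by analyticity. Its limits at $\pm\infty$ make it a multiple of $\Psi(\alpha+1)-\Psi(\alpha)=0$, which is false. We may thus choose $a_1,a_2,a_3\in(-2,2)$ such that the vectors $\mathbf 1,p^0,p^1\in\mathbb R^3$ are independent, where $p^x_j=\Psi(a_j+x)$.

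Put $q_j^x=\Psi(a_j+(1+\delta)x)$. For some $\delta_0\in(0,1)$ and all $0\le\delta\le\delta_0$, the matrix with rows $\mathbf 1,q^0,q^1$ has a uniformly bounded inverse.

Both laws take $\alpha$ uniform on $\{a_1,a_2,a_3\}$. The first has $\theta=1$ and fair coin treatments. For a history $h$ of length $t$, let $\mu(h)\in\mathbb R^3$ have entries $\mu_j(h)=\mathbb P(h,\alpha=a_j)$ under this law. Then $\mu_j(h)\ge b^t/3$ for a constant $b\in(0,1)$.

The second law has $\theta=1+\delta$. We define its masses $\mu'$ recursively, starting from $\mu'(\emptyset)=\mu(\emptyset)$. We maintain, for a constant $B\ge1$,
$$\mathbf 1\cdot\mu'(h)=\mathbf 1\cdot\mu(h),\qquad \|\mu'(h)-\mu(h)\|_\infty\le B^t\delta.\tag{17}$$

Given $h$, put $\pi^0=\mu'(h)/2+v$ and $\pi^1=\mu'(h)/2-v$, where $v\in\mathbb R^3$ is the unique solution of
$$\mathbf 1\cdot v=0,\qquad q^x\cdot\pi^x=p^x\cdot\mu(h)/2\quad(x=0,1).$$
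By (17) and the bounded inverse, $\|v\|_\infty\le C_3B^t\delta$, where $C_3$ does not depend on $B$. With entrywise products, extend the history by a treatment $x$ and an outcome through
$$\mu'(h,x,1)=q^x\circ\pi^x,\qquad \mu'(h,x,0)=(\mathbf 1-q^x)\circ\pi^x .$$
The equations for $v$ give the first part of (17) at length $t+1$. The new discrepancy is at most $(1/2+C_3)B^t\delta+C\delta$. So the second part holds for a sufficiently large constant $B\ge C_3$.

Now take $\delta=\min\{\delta_0,1/24\}(b/B)^T$. For every history of length $t<T$, we have $\mu_j'(h)\ge b^T/4$ and $|v_j|\le b^T/24$. Hence
$$\mathbb P'(W_{t+1}=1\mid h,\alpha=a_j):=\frac{\pi_j^1}{\mu'_j(h)}=\frac12-\frac{v_j}{\mu'_j(h)}\in\Big[\frac13,\frac23\Big].$$
These propensities define a law in $\mathcal P_T$ with masses $\mu'$. By (17), it has the same distribution of observables as the first law. Thus $\mathcal D(T)\ge\delta$. ∎

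### Proof of Proposition 7

Let $\mathcal C$ be the Chebyshev polynomial of degree $T+1$, and put $\epsilon=5^{-T-1}/2$. Take $K=[-1,1]^2$ and $R=1/2$. Let $Z_t$ be a pair of independent Bernoulli variables with success probabilities
$$\frac12+\frac\alpha{16}\qquad\text{and}\qquad\frac12+\frac{\theta+\epsilon\,\mathcal C(\alpha)}{16}.$$

The Chebyshev recurrence gives $|\epsilon\,\mathcal C(z)|\le1/2$ for $|z|\le2$. The log-likelihood is therefore holomorphic and bounded on $\mathcal U$, uniformly in $T$. Cauchy's estimate gives $|\epsilon\,\mathcal C'|\le1/2$ on $[-1,1]$. So the map from $(\theta,\alpha)$ to the two probabilities has a uniformly Lipschitz inverse, and Pinsker's inequality gives Assumption 2.

Under $\theta=\pm\epsilon/2$, draw $\alpha$ uniformly from the $T+1$ roots of $\mathcal C(\alpha)=\mp1/2$, all of which lie in $(-1,1)$. In both cases, the second coordinate of $Z_t$ is a fair coin. The joint law of the first coordinates depends only on the first $T$ moments of $\alpha$. These moments agree by Newton's identities, because the polynomials $\mathcal C\pm1/2$ differ only in their constant terms. ∎
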